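\documentclass{amsart}
\usepackage{amssymb}

\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\St}{St}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\leg}[2]{\left(\frac{#1}{#2}\right)}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\begin{document}

\title[A fast Jacobi symbol transform]{A fast Jacobi symbol transform and the
computation of quadratic twists of $L$-functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The $X\times X$ matrix of Jacobi symbols is shown to admit exact multiplication
by an arbitrary vector in time $X^{1+\epsilon}$. As a consequence, the
$L$-functions of all quadratic twists of an elliptic curve with discriminant up
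to $Q$, together with their derivatives, can be computed on any fixed disc in
total time $Q^{1+\epsilon}$. The algorithms are deterministic and unconditional,
and the exponents are optimal up to $\epsilon$.
\end{abstract}

\maketitle

\section{Introduction}\label{intro}

Let $\chi_d(n)=\leg{d}{n}$ be the Kronecker symbol, and let $a(1),\ldots,a(X)$
be arbitrary coefficients. This article is about computing all of the sums
\begin{equation}\label{S def}
S(d):=\sum_{n\le X}a(n)\chi_d(n),\qquad 1\le |d|\le X.
\end{equation}
Direct summation takes about $X^2$ operations. We show that, as with the discrete
Fourier transform, the cost can be made almost proportional to the length of the
input. Running times are in bit operations on a random access machine.

\begin{theorem}\label{main thm}
Fix $\epsilon>0$ and $A>0$. There is a deterministic algorithm that, given
integers $a(1),\ldots,a(X)$ with $|a(n)|\le X^A$, computes all the sums
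\eqref{S def} exactly in time $O(X^{1+\epsilon})$.
\end{theorem}

No multiplicativity or other structure is asked of $a(n)$. The theorem is a
computational counterpart of Heath-Brown's quadratic large sieve \cite{hb}. Our
main application is to the quadratic twists $E_d$ of an elliptic curve $E$.

\begin{theorem}\label{ec thm}
Fix an elliptic curve $E/\Q$ and positive numbers $\epsilon$, $A$, $R$. In
deterministic time $O(Q^{1+\epsilon})$ one can compute, for all fundamental
discriminants $d$ with $|d|\le Q$, polynomials $P_d$ of degree $O(\log Q)$ such
that
\[
|L(s,E_d)-P_d(s)|\le Q^{-A}\qquad\text{for } |s-1|\le R.
\]
\end{theorem}

After this precomputation, a value of $L(s,E_d)$ or of a fixed derivative in a
smaller disc costs a power of $\log Q$. This covers the central derivatives
$L'(1,E_d)$ and the values needed in a search for low zeros. There are $\asymp Q$
twists, so the exponent $1$ cannot be lowered. The approximate functional
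equation spends $Q^{1+o(1)}$ operations on a \emph{single} twist of size $Q$, and
$Q^{2+o(1)}$ on the family.

Theorem~\ref{ec thm} follows from a statement in arbitrary degree. Fix integers
$k,N\ge1$, a sequence $a(n)\ll n^{O(1)}$, and functions $L_\infty^{\pm}(s)$, each
a product of $k$ factors $\pi^{-s/2}\Gamma((s+\mu)/2)$ with fixed shifts $\mu$.
Put $L(s,d)=\sum a(n)\chi_d(n)n^{-s}$. Let $\mathcal D$ be a set of fundamental
discriminants such that, for $d\in\mathcal D$, the function
\[
\Lambda(s,d):=(N|d|^k)^{s/2}L_\infty^{\operatorname{sgn}d}(s)L(s,d)
\]
is entire, is bounded in vertical strips, and satisfies
$\Lambda(s,d)=\omega_d\overline{\Lambda(1-\bar s,d)}$ with $|\omega_d|=1$. These
conditions hold for the twists, coprime to the conductor, of a unitary cuspidal
automorphic $L$-function of degree $k\ge2$ over $\Q$.

\begin{theorem}\label{general thm}
Fix positive numbers $\epsilon$, $A$, $R$. Suppose that we are given the
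$d\in\mathcal D$ with $|d|\le Q$ and, to a sufficient number $O(\log Q)$ of bits,
the $\omega_d$, the shifts $\mu$, and the $a(n)$ with $n\le Q^{k/2+\epsilon}$.
Then in time $O(Q^{\max(1,k/2)+2\epsilon})$ one can compute, for all these $d$,
polynomials of degree $O(\log Q)$ that are within $Q^{-A}$ of $L(s,d)$ for
$|s-1/2|\le R$.
\end{theorem}

So in every degree $k\ge2$ the whole family costs essentially what the approximate
functional equation charges for its largest member.

Our starting point is the algorithm of Hiary \cite{hiary}, a conductor-aspect
version of the Odlyzko--Sch\"onhage algorithm \cite{os}. It treats the case $k=1$,
losing only powers of $\log Q$, and Hiary suggests there that an extension to
families of elliptic curves might be possible. His method evaluates sums of length
$Y$ for $Q$ characters in about $Y^2+Q$ operations. This is ideal when
$Y\approx\sqrt Q$, but saves nothing at the length $Y\approx Q$ that an elliptic
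curve requires.

For the central value $L(1,E_d)$ alone there are faster methods based on
Waldspurger's formula. Enumerating lattice points in ternary theta series takes
time about $Q^{3/2}$ \cite{rv,mrvt}, and fast multiplication of power series gives
almost linear time when the relevant form of weight $3/2$ is expressed through
products, as in \cite{htw}. Heegner points can test in about $|d|^{1/2}$ steps
whether $L'(1,E_d)$ is non-zero, but this test does not give its value
\cite{elkies,watkins}. Vishe \cite{vishe2} saves a power for a single twist whose
modulus factors suitably. We know of no earlier power saving over $Q^2$ for the
whole family at a general point $s$, or over $X^2$ for the sums \eqref{S def}.

Here is an outline of the method. Take $C=X^{1+\delta}$ with $\delta$ small, and
put $\rho=X/C$. As in \cite{hiary}, Gauss sums turn the $S(d)$ into Fourier
coefficients. The function in question is a sum of bumps of width $1/C$ at the
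fractions $b/n$, and we need it at about $C$ points. Its value at one point is a
signed sum over the vectors of length $\ll\rho$ in a plane lattice of covolume
$1/C$, and typically has $C\rho^2$ terms. We do not add up these terms. Instead we
use lattice reduction to sort the required values into a few arrays, and show that
each array consists of the Fourier coefficients of a similar sum in \emph{three}
dimensions. The covolume and the radius are unchanged, so the new sum has only
$C\rho^3$ terms. Every further dimension gains another factor $\rho$, and after
about $1/\delta$ steps nothing is left to add. At each step a few lattices are too
skew for this count, and there we sum directly.

The signs survive these steps because the Jacobi symbol is the two-dimensional case
of a splitting of the double cover of $\SL_j(\R)$ that exists for every $j$. This
goes back to Kubota \cite{kubota} and Bass--Milnor--Serre \cite{bms}; see
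\cite{karasiewicz} for $j=3$. Our functions $F_j$ are modeled on the Fourier
expansion of Piatetski-Shapiro and Shalika \cite{ps,shalika}. Our sums $B_j$ are
incomplete metaplectic Eisenstein series, and Theorem~\ref{identity} is an
unfolding of the kind used to find the Whittaker coefficients of such series
\cite{kubota,bbf}. Grouping points that become close after reduction to a
fundamental domain is an idea used on $\SL_2$ by Vishe \cite{vishe1,vishe2}. The
new feature is that raising the dimension can be used as a step in an algorithm,
for arbitrary coefficients.

The algorithm is developed in Sections \ref{main sum}--\ref{multi} and analyzed in
Section~\ref{main proof}. Section~\ref{L proof} deduces the results on
$L$-functions, and Section~\ref{improvements} lists what remains open. Four lemmas
used along the way are proved in Section~\ref{lemmas}.

\section{The main sum}\label{main sum}

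We first reduce Theorem~\ref{main thm} to the case where $d>0$ and $a(n)$ is
supported on squarefree $n\equiv1\pmod4$.

Write $n=2^\alpha3^\beta n'$ and $d=\pm3^\lambda d'$, where $(n',6)=1$, $d'>0$ and
$3\nmid d'$. Then
\[
\leg dn=\leg d{2^\alpha3^\beta}\leg{\pm3^\lambda}{n'}\leg{d'}{n'}.
\]
Once $\alpha,\beta,\lambda$ and the sign are fixed, the first factor depends only
on $d$ and the second only on $n'$. At the cost of a factor $O(\log^3X)$ we may
therefore assume that $d>0$, $3\nmid d$ and $(n,6)=1$. If $n\equiv3\pmod 4$ we use
$\leg dn=\leg d3\leg d{3n}$. After replacing $X$ by $3X$, we are left with sums
over $n\equiv1\pmod4$.

Next write $n=n_0\nu^2$ with $n_0$ squarefree, so that $n_0\equiv1\pmod 4$.
Detecting $(d,\nu)=1$ with the M\"obius function gives
\[
S(d)=\sum_{l\mid d}\mu(l)\sum_{n_0\le X/l^2}
\Big[\leg l{n_0}\sum_{\nu:\ l\mid\nu}a(n_0\nu^2)\Big]\leg{d/l}{n_0}.
\]
For each $l\le\sqrt X$ this is a problem of the desired type and of size
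$X/l\ge\sqrt X$, with coefficients bounded by a fixed power of its size. The
brackets are formed by sieving in time $X(\log X)^{O(1)}$, and
$\sum_l(X/l)^{1+\epsilon}\ll X^{1+\epsilon}$. This completes the reduction.

Put $e(x)=e^{2\pi ix}$. For squarefree $n\equiv1\pmod4$ and every integer $d$,
Gauss's evaluation reads $\sum_{b\bmod n}\leg bn e(bd/n)=\sqrt n\leg dn$. So,
after multiplying $a(n)$ by $\sqrt n$ and rescaling, it is enough to solve the
following problem. Given numbers $a(n)$ with $O(\log X)$ bits and $|a(n)|\le1$,
supported on $1\le n\le X$, $n\equiv 1\pmod 4$, compute
\begin{equation}\label{T def}
T(d):=\sum_{n}\frac{a(n)}{n}\sum_{b\bmod n}\leg bn e\Big(\frac{bd}n\Big),
\qquad 1\le d\le X,
\end{equation}
to within $X^{-A}$, for an arbitrary fixed $A$. The integers $S(d)$ are then
recovered by rounding.

We may assume that $X$ is a large power of $2$. Fix integers $m\ge3$ and $K>m$, to
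be chosen in Section~\ref{main proof}. Put $\delta=1/(m-2)$, let $C$ and $H$ be the
least powers of $2$ with
\begin{equation}\label{parameters}
C\ge X^{1+\delta},\qquad H\ge X^{1/m^3},
\end{equation}
and set $\rho=X/C$ and $\ell=\log_2X$. All dimensions below are at most $m$.
Implied constants may depend on $m$ and $K$, but \emph{the exponent in a bound
$C^{O(1)}$ depends only on $m$}.

Let $\eta$ be the $(K+2)$-fold convolution of the uniform probability density on
$[-1/(2K+4),1/(2K+4)]$. It is a piecewise polynomial with $K$ continuous
derivatives, supported in $[-1/2,1/2]$, and
\[
\hat\eta(\xi):=\int_\R\eta(y)e(-\xi y)\,dy
=\Big(\frac{\sin(\pi\xi/(K+2))}{\pi\xi/(K+2)}\Big)^{K+2}.
\]
In particular, $\hat\eta(\xi)\ge1/2$ for $|\xi|\le1$.

\section{The double cover}\label{cover}

For $n\ge3$ the group $\GL_n^+(\R)$ has fundamental group of order $2$. Let $G_j$
be the inverse image of the upper left block $\GL_j^+(\R)$ in the universal cover
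of $\GL_n^+(\R)$, for any $n\ge\max(j,3)$. Let $\zeta$ generate the kernel of the
covering. Then $G_1=\R_{>0}\times\{1,\zeta\}$, and $G_j$ is connected for $j\ge2$.
The maps $h\mapsto\diag(h,1)$ and $h\mapsto\diag(1,h)$ lift uniquely to continuous
homomorphisms $G_j\to G_{j+1}$ that fix $\zeta$.

The upper, or lower, triangular matrices with positive diagonal form a contractible
group, and so have canonical lifts. We always use these lifts, and we lift matrices
near $I$ to elements near the identity. Entries, determinants and products with
vectors refer to the underlying matrix. The letters $v,w,r,z$ denote rows, $x,y,\xi$
denote columns, and $\be_1,\be_2,\ldots$ are the standard rows.

We use two decompositions of $G_{j+1}$. For $h\in G_j$ and $x\in\R^j$ put
\[
p(h,x):=\begin{pmatrix}I&x\\0&1\end{pmatrix}\begin{pmatrix}h&0\\0&1\end{pmatrix},
\qquad\text{so that}\qquad p(h,x)p(h',x')=p(hh',x+hx').
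\]
For a row $r$ with positive last entry, let $q(r)$ be the identity matrix with its
last row replaced by $r$. An element of $G_{j+1}$ with last row $r$ is uniquely of
the form $p(h,x)q(r)$. Similarly, if $g\in G_{j+1}$ has upper left entry $t>0$, then
uniquely
\begin{equation}\label{ldu}
g=\begin{pmatrix}1&0\\y&I\end{pmatrix}
\begin{pmatrix}t&0\\0&g^\flat\end{pmatrix}
\begin{pmatrix}1&z\\0&I\end{pmatrix},\qquad g^\flat\in G_j.
\end{equation}
The first row of $g$ is $t(1,z)$. For a row $w$, we write $w^\flat$ for $w$ with its
first entry deleted. The block matrix identities that we use hold in the cover and
not just for matrices, since they are evident when the triangular factors are
trivial, and they extend by continuity.

Let $\Gamma_j\subset\SL_j(\Z)$ consist of the matrices that are upper unitriangular
modulo $4$. By Lemma~\ref{splitting}, $\Gamma_j$ lifts to a subgroup of $G_j$. The
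lifts are compatible with both embeddings, and they are the canonical ones on
triangular matrices. From now on $\Gamma_j$ means this subgroup. Its elements with
last row $\be_j$ are then the $p(\gamma,l)$ with $\gamma\in\Gamma_{j-1}$ and
$l\in\Z^{j-1}$. Its elements with first row $\be_1$ form the subgroup
\[
\Gamma_j':=\Big\{\begin{pmatrix}1&0\\y&I\end{pmatrix}
\begin{pmatrix}1&0\\0&\gamma\end{pmatrix}:\ y\in4\Z^{j-1},\ \gamma\in\Gamma_{j-1}\Big\}.
\]

For $j\ge2$, the last rows of elements of $\Gamma_j$ are the primitive vectors
congruent to $\be_j$ modulo $4$. The first rows, which index
$\Gamma_j'\backslash\Gamma_j$, are the primitive $v$ with $v_1\equiv1\pmod4$. To
complete such a row to an element of $\Gamma_j$, complete it in $\SL_j(\Z)$ by
Euclid's algorithm, and then correct the other rows using the surjectivity of
$\SL_{j-1}(\Z)\to\SL_{j-1}(\Z/4)$. This takes polynomial time.

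The Jacobi symbol enters through Lemma~\ref{sign}: if $\gamma\in\Gamma_2$ has first
row $(n,b)$ with $n>0$, then $\gamma^\flat$ is $1/n$ or $\zeta/n$ according as
$\leg bn$ is $1$ or $-1$.

\section{Exponential sums}\label{exp sums}

Call a function $\Phi$ on $G_j\times\Z^j$ \emph{invariant} if
$\Phi(\gamma g,w)=\Phi(g,w\gamma)$ for all $\gamma\in\Gamma_j$. Thus, apart from the
choice of sheet, $\Phi$ is a function of the lattice $\Z^jg$, some data modulo $4$,
and a marked vector $wg$. We construct two sequences of invariant functions.

The first sequence carries the input to higher dimensions. For $r\in\R^j$ let
\[
\varphi_j(r):=\eta(0)^{-j}\,\eta(r_1)\cdots\eta(r_{j-1})\,\eta(r_j-1),
\]
so that $\varphi_j(\be_j)=1$. For $h>0$ and $n\in\Z$ put
\[
F_1(h,n):=a(n)\varphi_1(nh),\qquad F_1(\zeta h,n):=-F_1(h,n).
\]
Given an invariant $F_j$, form the exponential sum
\begin{equation}\label{calF}
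\mathcal F_j(h,x):=\sum_{w\in\Z^j}F_j(h,w)e(wx).
\end{equation}
It satisfies
\begin{equation}\label{calF inv}
\mathcal F_j(\gamma h,\gamma x+l)=\mathcal F_j(h,x)\qquad
(\gamma\in\Gamma_j,\ l\in\Z^j).
\end{equation}
Now let $g\in G_{j+1}$, $w\in\Z^{j+1}$ and $r=wg$. If $w$ is the last row of some
$\gamma\in\Gamma_{j+1}$ and $\varphi_{j+1}(r)\ne0$, define
\begin{equation}\label{F def}
F_{j+1}(g,w):=\varphi_{j+1}(r)\mathcal F_j(h,x),\qquad\text{where }
\gamma g=p(h,x)q(r).
\end{equation}
Otherwise put $F_{j+1}(g,w)=0$. By \eqref{calF inv} the choice of $\gamma$ does not
matter, and it follows that $F_{j+1}$ is invariant. Note that
\begin{equation}\label{F on p}
F_{j+1}(p(h,x),\be_{j+1})=\mathcal F_j(h,x).
\end{equation}

The second sequence leads to the output. In the notation of \eqref{ldu}, put
\[
\psi_{j+1}(g,w):=t^{-j}\,\eta(z_1)\cdots\eta(z_j)\,F_j(g^\flat,w^\flat)
\]
if $t>0$, and $\psi_{j+1}(g,w):=0$ otherwise. Replace $(g,w)$ by
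$(\gamma g,w\gamma^{-1})$, where $\gamma\in\Gamma'_{j+1}$ has lower right block
$\gamma_0$. Then $t$ and $z$ are unchanged, and $(g^\flat,w^\flat)$ becomes
$(\gamma_0g^\flat,w^\flat\gamma_0^{-1})$. So $\psi_{j+1}$ is unchanged, and we may
define the invariant function
\begin{equation}\label{B def}
B_{j+1}(g,w):=\sum_{\gamma\in\Gamma'_{j+1}\backslash\Gamma_{j+1}}
\psi_{j+1}(\gamma g,w\gamma^{-1})\qquad(j\ge1).
\end{equation}
Finally, put $B_1(h,d):=T(d)$ for $h>0$ and $d\in\Z$.

By Lemma~\ref{size}, the sums \eqref{calF} and \eqref{B def} are locally finite and
have $K$ continuous derivatives. If $\det g\asymp1/C$, then \eqref{B def} involves
only those $\gamma$ whose first row $v$ satisfies $|vg|\ll\rho$. The algorithm rests
on the following exact relation between consecutive dimensions.

\begin{theorem}\label{identity}
Let $1\le j<m$ and $h\in G_j$, with $h$ in the identity component if $j=1$. Then
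\begin{equation}\label{key}
B_{j+1}(p(h,x),\be_{j+1})=\sum_{w\in\Z^j}\hat\eta\big((wh)_1\big)B_j(h,w)\,e(wx).
\end{equation}
\end{theorem}

\begin{proof}
By invariance the left side is $\Z^j$-periodic in $x$. It has $K>j$ continuous
derivatives, so it suffices to compute its Fourier coefficients.

Let $j=1$, and let $\gamma$ have first row $(n,b)$. Only $n>0$ contributes. For
$g=\gamma p(h,x)$ we have $t=nh$, $z=(x+b/n)/h$ and $g^\flat=\gamma^\flat$, while
$(\be_2\gamma^{-1})^\flat=n$. By Lemma~\ref{sign}, the left side of \eqref{key} is
\[
\sum_n\frac{a(n)}{nh}\sum_{b\in\Z}\leg bn\eta\Big(\frac{x+b/n}h\Big).
\]
Its $d$-th Fourier coefficient is $\hat\eta(dh)T(d)$, as claimed.

Let $j\ge2$. The coset of $\gamma$ contributes only if
$(\be_{j+1}\gamma^{-1})^\flat\in\be_j\Gamma_j$. In that case, multiplying $\gamma$ on
the left by an element of $\Gamma'_{j+1}$, we can arrange that
$\be_{j+1}\gamma^{-1}=(c,0,\ldots,0,1)$. Here $4\mid c$, so a further lower
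triangular element of $\Gamma'_{j+1}$ makes $c=0$. Thus every contributing coset
contains an element $p(\gamma',l)$. Since a coset is determined by its first row,
we may sum over $\gamma'\in\Gamma_j'\backslash\Gamma_j$ and
$l=(l_1,0,\ldots,0)^{\mathsf T}$ with $l_1\in\Z$.

Fix $\gamma'$, and put $h'=\gamma'h$, $w'=w\gamma'^{-1}$ and $x'=\gamma'x+l$. Then
$p(\gamma',l)p(h,x)=p(h',x')$ and $e(wx)=e(w'x')$. We may assume that the upper left
entry of $h'$ is positive. Let $y,t,h_0,z$ be the coordinates \eqref{ldu} of $h'$,
with $h_0=h'^\flat$, and split $x'$ into its first entry $x_1'$ and the remaining
column $x''$. Multiplying out shows that the coordinates \eqref{ldu} of $p(h',x')$
are
\[
\begin{pmatrix}y\\0\end{pmatrix},\qquad t,\qquad p(h_0,x''-yx_1'),\qquad (z,x_1'/t).
\]
Hence, by \eqref{F on p},
\[
\psi_{j+1}(p(h',x'),\be_{j+1})
=t^{-j}\eta(x_1'/t)\,\mathcal F_{j-1}(h_0,x''-yx_1')\prod_{i<j}\eta(z_i).
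\]
This is periodic in $x''$. The sum over $l_1$ unfolds the integral that defines the
$w$-th Fourier coefficient to the region $x_1'\in\R$, $x''\in[0,1]^{j-1}$.
Integration in $x''$ against $e(-w'^\flat x'')$ replaces $\mathcal F_{j-1}$ by
\[
F_{j-1}(h_0,w'^\flat)\,e(-w'^\flat y\,x_1').
\]
The integral that remains is
\[
\int_\R\eta(x_1'/t)\,e\big(-(w_1'+w'^\flat y)x_1'\big)\,dx_1'
=t\,\hat\eta\big(t(w_1'+w'^\flat y)\big).
\]
The first column of $h'$ has entries $t$ and $ty$, so
$t(w_1'+w'^\flat y)=(w'h')_1=(wh)_1$. The contribution of $\gamma'$ is therefore
$\hat\eta((wh)_1)\,\psi_j(\gamma'h,w\gamma'^{-1})$. Summing over $\gamma'$ gives
\eqref{key}.
\end{proof}

Thus one Fourier transform takes us from values of $F_j$ to values of $F_{j+1}$, and
one takes us from values of $B_{j+1}$ back to values of $B_j$.

\section{Multiple evaluations algorithm}\label{multi}

The transforms just described are performed for a fixed $h$, and we can afford only
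a small number of different $h$. We arrange this by reduction and interpolation. All
matrices in this section have rational entries with $O(\log X)$ bits.

Let $g\in G_j$. The algorithm of \cite{lll} finds, in polynomial time, a positively
oriented basis $b_1,\ldots,b_j$ of $\Z^jg$ with $\prod|b_i|\ll\det g$. Let
$D=\diag(D_1,\ldots,D_j)$, where $D_i$ is the power of $2$ with $D_i\le|b_i|<2D_i$.
The matrix with rows $b_i$ is $D\kappa$, where $\kappa$ lies in a fixed compact subset
of $\GL_j^+(\R)$. Fixing representatives $\tau$ for the finitely many cosets of
$\Gamma_j$ in $\SL_j(\Z)$, we obtain
\begin{equation}\label{reduction}
g=\gamma h_*,\qquad\gamma\in\Gamma_j,\qquad h_*\in G_j\text{ lying over }\tau D\kappa.
\end{equation}
Call the lattice \emph{bounded} if it contains $j$ independent vectors of length
$\ll1$. This is equivalent to $D_i\ll1$ for all $i$. In that case its vectors of
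length $\ll1$ lie in a box of $O(1/\det g)$ points, which is easily listed.

A \emph{frame} of rank $j$ is an element $h\in G_j$ lying over $\tau D\kappa$, where
$\kappa$ belongs to a fixed compact neighborhood of the set above and has entries in
$H^{-1}\Z$. We regard $\tau,D,\kappa$ as part of the frame. We shall use only frames
with $D_i\ll1$ and $\det h\gg1/C$. Their number is
\begin{equation}\label{frame count}
\ll H^{j^2}\ell^j.
\end{equation}
The \emph{grid} of a frame is
\[
\mathcal X(h):=\{\tau D\xi:\ \xi\in H^{-1}\Z^j\}/\Z^j
=\tau\prod_{i=1}^j(M_i^{-1}\Z/\Z),\qquad M_i:=H/D_i.
\]
The $M_i$ are powers of $2$, and the grid has $\ll H^j/\det h$ points. A Fourier
transform on it is an ordinary fast Fourier transform in which the frequency $w$ is
indexed by $w\tau$ modulo $(M_1,\ldots,M_j)$.

By the \emph{right derivatives} of $\Phi(\cdot,w)$ at $g$ we mean the partial
derivatives of order at most $K$ of $u\mapsto\Phi(gu,w)$, with respect to the entries
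of $u$, at $u=I$. Let $\Phi$ be invariant. In the notation of \eqref{reduction},
$\Phi(g,w)$ is the value at $\kappa'=\kappa$ of
\begin{equation}\label{interp}
\kappa'\longmapsto\Phi(h_*\kappa^{-1}\kappa',w\gamma).
\end{equation}
Apply Lagrange interpolation in each entry of $\kappa'$, with $K$ consecutive nodes
from $H^{-1}\Z$. This expresses $\Phi(g,w)$ as a combination, with bounded weights, of
$O(1)$ values $\Phi(h,w\gamma)$ at frames $h$ with the same $\tau$ and $D$. The error
is $O(H^{-K})$ times a bound for the right derivatives near $g$. In both uses below,
Lemma~\ref{size} makes this error $\ll C^{O(1)}H^{-K}$.

\subsection*{Evaluating $F_j$}
We claim that, after a precomputation, any value of $F_j$ can be found in time
$\ell^{O(1)}$. This is clear for $j=1$. Suppose that it holds for $j$.

By Lemma~\ref{size}, $F_j(h,w)$ vanishes unless $\Z^jh$ is bounded, $\det h\gg1/X$ and
$|wh|\ll1$. For every frame with the first two properties, compute the $O(X)$ values
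$F_j(h,w)$ that may be non-zero. Then obtain $\mathcal F_j(h,x)$ for all
$x\in\mathcal X(h)$ by a fast Fourier transform, and store the results. By
\eqref{frame count}, this takes time
\begin{equation}\label{F cost}
\ll H^{j^2+j}X\ell^{O(1)}.
\end{equation}

By \eqref{F def}, a value of $F_{j+1}$ requires one value $\mathcal F_j(h,x)$, at a
general point. Reduce $h=\gamma h_*$ as in \eqref{reduction}, and write
$\gamma^{-1}x=\tau D\xi$. If $D$ is outside the stored range, the value is $0$.
Otherwise, by \eqref{calF inv}, it is the value at $(\kappa,\xi)$ of
\[
(\kappa',\xi')\longmapsto\sum_wF_j(h_*\kappa^{-1}\kappa',w)\,e(w\tau D\xi').
\]
There are $O(X)$ terms, and each has $|w\tau D|\ll1$. So the derivatives of order at
most $K$ are $\ll X^j$. Interpolation in $\kappa'$ and $\xi'$ together now recovers the
value from $O(1)$ stored numbers. This proves the claim for $j+1$. Each step multiplies
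the previous error by $O(X)$ and adds $O(X^jH^{-K})$, so all the $F_j$ are obtained
with error $\ll C^{O(1)}H^{-K}$.

\subsection*{Evaluating $B_j$}
Put $\rho_j=\rho\ell^j$. We first decide at which frames $B_j$ is needed. Let
$\mathcal H_1$ consist of the single frame $h=1/C$, with $D=1/C$ and $\tau=\kappa=1$.
Given $\mathcal H_j$, reduce $g=p(h,x)$ as in \eqref{reduction}, for all
$h\in\mathcal H_j$ and $x\in\mathcal X(h)$. Call $x$ \emph{good} if all the resulting
diagonal entries are at most $\rho_{j+1}$, and \emph{bad} otherwise. Let
$\mathcal H_{j+1}$ be the set of frames that occur in the interpolation \eqref{interp}
at the good points.

Passing from $g$ to one of these frames changes the determinant by a factor
$1+O(1/H)$. So every $h\in\mathcal H_j$ satisfies
\begin{equation}\label{H props}
D_i\le\rho_j\quad(1\le i\le j),\qquad \prod_iD_i\asymp\det h\asymp1/C.
\end{equation}
In particular $\Z^jh$ is bounded, and hence so is $\Z^{j+1}p(h,x)$ for every $x$.
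Since $C\rho^m=X\rho^{m-1}\le X^{-\delta}$, the conditions \eqref{H props} cannot be
met when $j=m$ and $X$ is large. Therefore $\mathcal H_m$ is empty.

Now take $j=m-1,m-2,\ldots,1$ in turn. For each $h\in\mathcal H_j$ we compute a table
of the values
\begin{equation}\label{table}
B_j(h,w),\qquad|wh|\le2,\quad|(wh)_1|\le1,
\end{equation}
in three steps.

\emph{Step 1.} For good $x\in\mathcal X(h)$, find $B_{j+1}(p(h,x),\be_{j+1})$ by
interpolation from the tables of rank $j+1$. The values required are
$B_{j+1}(h',\be_{j+1}\gamma)$ with $h'=h_*\kappa^{-1}\kappa'$. They are in the tables,
because
\[
\be_{j+1}\gamma h'=\be_{j+1}\,p(h,x)\,\kappa^{-1}\kappa'=\be_{j+1}+O(1/H).
\]

\emph{Step 2.} For bad $x\in\mathcal X(h)$, sum the series \eqref{B def} for
$B_{j+1}(p(h,x),\be_{j+1})$ term by term, using the evaluation of $F_j$ above. A first
row $v=(v',l)$ can contribute only if $|v'h|\ll\rho$ and $|v'x+l|\ll\rho$. So $v'\tau$
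lies in a box, and each $v'$ allows $O(1)$ values of $l$. By \eqref{H props}, the
number of rows to be examined is
\begin{equation}\label{direct}
\ll\prod_{i=1}^j(1+\rho/D_i)\ll\prod_{i=1}^j(\rho_j/D_i)\ll C\rho^j\ell^{j^2}.
\end{equation}

\emph{Step 3.} Apply the inverse Fourier transform on $\mathcal X(h)$, and divide the
entry at $w$ by $\hat\eta((wh)_1)\ge1/2$.

By Theorem~\ref{identity}, Step 3 returns \eqref{table} apart from aliasing, which we
now bound. We have
\[
p(h,\tau D(\xi+\xi'))=p(h,\tau D\xi)\,p(I,\kappa^{-1}\xi').
\]
So, by Lemma~\ref{size}, the left side of \eqref{key} at $x=\tau D\xi$ has derivatives
in $\xi$ of order at most $K$ that are $\ll C^{O(1)}$. Integration by parts shows that
its $w'$-th Fourier coefficient is $\ll C^{O(1)}|w'\tau D|^{-K}$. The frequencies $w'$
confused with $w$ are those with $w'\tau D=w\tau D+Hn$, where $0\ne n\in\Z^j$. As
$|w\tau D|\ll1$ and $K>j$, their total contribution is $\ll C^{O(1)}H^{-K}$.

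The last table, for $j=1$ and $h=1/C$, contains $T(d)$ for all $|d|\le C$.

\section{Proof of Theorem~\ref{main thm}}\label{main proof}

\begin{proof}
By Section~\ref{main sum}, it suffices to show that the algorithm of
Section~\ref{multi} finds the sums \eqref{T def} to within $X^{-A}$ in time
$O(X^{1+\epsilon})$.

Consider one frame $h\in\mathcal H_j$. Its grid has $\ll H^jC$ points. Lattice
reduction, arithmetic in the cover (Lemma~\ref{splitting}) and interpolation take time
$\ell^{O(1)}$ per point. So the classification of the points, Step 1 and Step 3 cost
$\ll H^jC\ell^{O(1)}$. By Lemma~\ref{bad}, there are $\ll H^j\rho^{-j-1}$ bad points.
Combined with \eqref{direct}, this bounds the cost of Step 2 by
\[
\ll H^j\rho^{-j-1}\cdot C\rho^j\ell^{O(1)}=H^j\,\frac C\rho\,\ell^{O(1)}.
\]
Sum over the frames using \eqref{frame count}, sum over $j<m$, and add the costs
\eqref{F cost}. By \eqref{parameters}, the total is
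\[
\ll H^{m^2+m}\,\frac C\rho\,\ell^{O(1)}
\ll X^{1+2/(m-2)+2/m}\,\ell^{O(1)}.
\]
We fix $m$ so large that this is $O(X^{1+\epsilon})$. The exponent of $X$ does not
depend on $K$.

It remains to bound the error. The values of $F_j$, the interpolation in Step 1 and the
aliasing in Step 3 each introduce errors $\ll C^{O(1)}H^{-K}$. In Step 2 the error in
$F_j$ is multiplied by the number of terms and by $t^{-j}\ll C^j$ (Lemma~\ref{size}),
hence by $C^{O(1)}$. Steps 1 and 3 multiply earlier errors by $O(1)$, and there are
fewer than $m$ rounds. So the final error is $\ll C^{O(1)}H^{-K}$, where the exponent
of $C$ depends only on $m$. Since $H\ge X^{1/m^3}$, a large enough fixed $K$ makes this
less than $X^{-A}/2$. All numbers that occur are bounded by a fixed power of $X$, so
working with $O(\log X)$ bits keeps the roundoff error below $X^{-A}/2$ as well.
\end{proof}

\section{Proofs of Theorems~\ref{ec thm} and \ref{general thm}}\label{L proof}

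\begin{proof}[Proof of Theorem~\ref{general thm}]
We may assume that $\epsilon\le1$. Let $|s-1/2|\le4R$, and let $c$ be a large constant.
Shifting the contour and using the functional equation gives
\begin{equation}\label{afe}
\Lambda(s,d)=I(s,d)+\omega_d\overline{I(1-\bar s,d)},\qquad
I(s,d):=\frac1{2\pi i}\int_{\re z=c}\Lambda(s+z,d)\,\frac{dz}z.
\end{equation}
Cut off the Dirichlet series in the integrand at $Y=Q^{k/2+\epsilon}$. This changes
$I(s,d)$ by
\[
\ll Q^{kc/2+O(1)}Y^{-c+O(1)}=Q^{-\epsilon c+O(1)},
\]
where the terms $O(1)$ do not depend on $c$. So the change is smaller than any
prescribed power of $Q$ once $c$ is large.

With $c$ fixed, the integrand is analytic in the strip $|\re z-c|\le1$, and by
Stirling's formula it is $\ll Q^{O(1)}e^{-|\im z|/2}$ there. The trapezoidal rule with
step $h$ therefore has error $\ll Q^{O(1)}e^{-2\pi/h}$; see \cite[\S5]{tw}. Take
$h\asymp1/\log Q$ and keep the nodes with $|\im z|\ll\log Q$. With suitable constants
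the error is again below any prescribed power of $Q$. There are $O(\log^2Q)$ nodes, and
they do not depend on $d$.

At each node we need the sums
\[
\sum_{n\le Y}\frac{a(n)}{n^{s+z}}\chi_d(n),\qquad|d|\le Q.
\]
Round the real and imaginary parts of the coefficients to $O(\log Q)$ bits, and apply
Theorem~\ref{main thm} with $X=\lceil\max(Q,Y)\rceil$ and a small enough exponent in
place of $\epsilon$. The other factors in the integrand take time $(\log Q)^{O(1)}$ for
each $d$. Since $1/L_\infty^\pm$ is entire, passing from $\Lambda(s,d)$ to $L(s,d)$
multiplies the error by at most $Q^{O(1)}$. So, for one $s$, we obtain all the $L(s,d)$
to within any prescribed power of $Q$ in time $O(Q^{\max(1,k/2)+3\epsilon/2})$.

Do this at $J$ equally spaced points of the circle $|s-1/2|=2R$, and form the
interpolating polynomial for each $d$. By \eqref{afe}, $L(s,d)\ll Q^{O(1)}$ for
$|s-1/2|\le4R$. Hermite's remainder formula then bounds the interpolation error on
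$|s-1/2|\le R$ by $O(2^{-J}Q^{O(1)})$. Errors in the interpolated values are magnified
by $O(1)$ on this disc. It remains to take $J$ to be a large multiple of $\log Q$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{ec thm}]
Let $N_E$ be the conductor of $E$. Write $d=d_0d_1$ as a product of coprime fundamental
discriminants (allowing $1$), where $d_0$ is composed of primes dividing $2N_E$ and
$(d_1,2N_E)=1$. There are finitely many possible $d_0$, and we treat them separately.

The curve $E'=E_{d_0}$ is modular \cite{bcdt}, and its conductor $N$ is prime to $d_1$.
Hence $L(s,E_d)=\sum a_{E'}(n)\chi_{d_1}(n)n^{-s}$ has conductor $Nd_1^2$, and its root
number is that of $E'$ times $\chi_{d_1}(-N)$; see \cite[Chapter 14]{ik}. So
$L(s+1/2,E_d)$ satisfies the hypotheses of Theorem~\ref{general thm}, with $k=2$ and
shifts $1/2$ and $3/2$. Schoof's algorithm \cite{schoof} gives each $a_{E'}(p)$ in time
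$(\log p)^{O(1)}$. The other coefficients and the list of discriminants are found by
sieving. The result follows on renaming $\epsilon$.
\end{proof}

\section{Improvements}\label{improvements}

The constants in Theorem~\ref{main thm} grow quickly as $\epsilon\to0$, mainly because
we interpolate in $m^2$ variables. We have not implemented the algorithm and make no
claim about its speed in practice. It would be useful to study the versions that stop
in dimension $3$ or $4$. On the theoretical side, one would like to replace
$X^\epsilon$ by a power of $\log X$.

Our results concern all discriminants up to a bound. They do not answer the question in
\cite{hiary} about windows $[Q,Q+\Delta)$ with $\Delta$ as small as $\sqrt Q$. Shifting
$d$ by $Q$ inserts a factor $e(bQ/n)$ in \eqref{T def}. The analogues of the $B_j$ then
oscillate too fast to be interpolated from a small number of frames.

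The Jacobi symbol was used only through the splitting of Section~\ref{cover}. Similar
splittings exist for the higher power residue symbols over number fields containing the
appropriate roots of unity \cite{bms}. We expect the method to extend to those symbols,
but have not carried this out.

\section{Lemmas}\label{lemmas}

\begin{lemma}\label{splitting}
There are homomorphisms $\Gamma_j\to G_j$ that lift the inclusions
$\Gamma_j\subset\GL_j^+(\R)$, commute with $\gamma\mapsto\diag(\gamma,1)$ and
$\gamma\mapsto\diag(1,\gamma)$, and send upper and lower unitriangular matrices to
their canonical lifts. For fixed $j$ and rational entries with $O(\log X)$ bits, these
lifts, and products and inverses in $G_j$, can be computed in time $(\log X)^{O(1)}$.
\end{lemma}

\begin{proof}
Let $\St(\mathcal O)$ be the stable Steinberg group of a ring $\mathcal O$, with
generators $x_{ab}(t)$. For $\mathcal O=\Z$ or $\Z/4$ it surjects onto
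$\SL(\mathcal O)$, with kernel $K_2(\mathcal O)$. We use three known facts.
\begin{enumerate}
\item The group $K_2(\Z)$ has order $2$, and is generated by
$\{-1,-1\}=(x_{12}(1)x_{21}(-1)x_{12}(1))^4$ \cite[\S10]{milnor}.
\item The group $K_2(\Z/4)$ has order $2$, and is generated by the image of
$\{-1,-1\}$ \cite{ds}.
\item The subgroup $U(\mathcal O)$ generated by the $x_{ab}(t)$ with $a<b$ maps
isomorphically onto the upper unitriangular group \cite[\S9]{milnor}.
\end{enumerate}
By continuity, the canonical lifts of the elementary matrices satisfy the Steinberg
relations. The word in (1) is a full turn in a plane, so it maps to $\zeta$. Hence
$\St(\Z)$ is the inverse image of $\SL(\Z)$ in $\bigcup_jG_j$.

Let $\gamma\in\Gamma_j$. By (1)--(3), exactly one of its two lifts to $\St(\Z)$ reduces
modulo $4$ to an element of $U(\Z/4)$. Choosing this lift defines a homomorphism. It
commutes with the two embeddings, because shifting all indices by one commutes with
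reduction and preserves $U(\Z/4)$. The elements $x_{ab}(t)$ with $a<b$, and $x_{ab}(4t)$
with $a>b$, are lifts of the chosen kind. This proves the assertion on triangular
matrices.

To compute in $G_j$, factor a matrix as a lower triangular matrix with positive diagonal
times a rotation. A lift is then specified by a rough approximation to one of the two
points of the spin group above the rotation. Multiplying two elements reduces to moving
a rotation past a triangular matrix. The latter is a product of $O(\log X)$ triangular
factors close to $I$, since a diagonal matrix with entries $X^{\pm O(1)}$ conjugates its
unipotent part close to $I$. Each factor moves the rotation only slightly, so its lift
can be followed using $O(\log X)$ bits. Inverses are found by testing both lifts.

Finally, write $\gamma\in\Gamma_j$ as a word in elementary matrices by Euclid's
algorithm. Evaluate the word in $G_j$, and also in the inverse image of $\SL_j(\Z/4)$ in
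$\St(\Z/4)$, which is a fixed finite group. The second result tells us whether the first
must be multiplied by $\zeta$.
\end{proof}

\begin{lemma}\label{sign}
If $\gamma\in\Gamma_2$ has first row $(n,b)$ with $n>0$, then $\gamma^\flat=1/n$ when
$\leg bn=1$, and $\gamma^\flat=\zeta/n$ when $\leg bn=-1$.
\end{lemma}

\begin{proof}
The map $g\mapsto g_{11}+ig_{12}$ is a homotopy equivalence from $\GL_2^+(\R)$ to
$\mathbb C^\times$. So an element of $G_2$ is a matrix together with a square root of
$g_{11}+ig_{12}$. When $g_{11}>0$, the component $g^\flat$ lies in $\R_{>0}$ exactly
when this is the principal square root.

For any $\gamma\in\Gamma_2$, with first row $(n,b)$, write its square root as
$\sigma(\gamma)\sqrt{n+ib}$, using the principal branch. The point $n+ib$ is not on the
negative real axis, since $b=0$ forces $n=1$. Put $J(n,b)=-\leg b{|n|}$ if $n$ and $b$
are both negative, and $J(n,b)=\leg b{|n|}$ otherwise. It suffices to show that
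$\sigma(\gamma)=J(n,b)$.

Right multiplication by elementary matrices in $\Gamma_2$ gives the moves
\[
(n,b)\mapsto(n,b\pm n),\qquad(n,b)\mapsto(n\pm4b,b).
\]
As the lifts are canonical, the square root is continued along the straight segment
joining the two rows. So $\sigma$ changes exactly when this segment crosses the negative
real axis. That happens only for the first move, when $n<0$ and $b$ changes sign.

The function $J$ obeys the same rule. For the first move this is clear from its
definition. For the second, note that when $b\ne0$ and $n$ is odd, $J(n,b)$ is the
Kronecker symbol $\leg{4b}n$, which has period $4|b|$ in $n$.

If $b\ne0$, then $|n|\ne2|b|$ because $n$ is odd. The first move can decrease $|b|$ if
$|n|<2|b|$, and the second can decrease $|n|$ if $|n|>2|b|$. So we eventually reach
$(1,0)$. There $\gamma$ is lower unitriangular, and $\sigma=J=1$.
\end{proof}

\begin{lemma}\label{size}
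\textup{(i)} If $F_j(g,w)\ne0$, then $|wg|\ll1$, $\det g\gg1/X$, and $\Z^jg$ is bounded.
The function $F_j(\cdot,w)$ has $K$ continuous derivatives, and its right derivatives
are $\ll X^{j-1}$.

\textup{(ii)} If $\psi_{j+1}(g,w)\ne0$, then $\det g\ll t\ll X\det g$, and the first row
of $g$ has length $\ll X\det g$. The sum \eqref{B def} is locally finite and has $K$
continuous derivatives. If $\det g\asymp1/C$ and $\Z^{j+1}g$ is bounded, then the right
derivatives of $B_{j+1}(\cdot,w)$ at $g$ are $\ll C^{2j}$.
\end{lemma}

\begin{proof}
(i) For $j=1$ we have $1/2\le nh\le3/2$ and $1\le n\le X$ on the support, and the claims
follow. Suppose that they hold for $j$. Then \eqref{calF} has $O(X)$ non-zero terms.

If \eqref{F def} is non-zero, then $r$ lies in a compact set on which $r_{j+1}\ge1/2$, so
$q(r)$ and its inverse are bounded. Also $\Z^jh$ is bounded and $\det h\gg1/X$. The
lattice $\Z^{j+1}p(h,x)$ contains $\be_{j+1}$. For every $v\in\Z^j$ it also contains a
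vector $(vh,vx+l)$ with $|vx+l|\le1/2$. So it is bounded, and the claims on the support
follow.

For $u$ near $I$ write $q(r)u=p(h',x')q(ru)$. Here $h'$ and $x'$ are smooth functions of
$(r,u)$ with bounded derivatives, equal to $I$ and $0$ at $u=I$. Then
\[
F_{j+1}(gu,w)=\varphi_{j+1}(ru)\sum_{w'}F_j(hh',w')\,e(w'x)\,e(w'hx').
\]
The $O(X)$ terms that matter have $|w'h|\ll1$. So the right derivatives are $\ll X^j$.

(ii) We have $\det g=t\det g^\flat$, and $1/X\ll\det g^\flat\ll1$ by (i). This gives the
bounds on $t$. The first row is $t(1,z)$ with $z$ bounded, which gives the bound on its
length and the local finiteness. In particular, $t$ is locally bounded away from $0$ on
the support of $\psi_{j+1}$.

For $u$ near $I$, let $t',h',z'$ be the last three coordinates \eqref{ldu} of
$\left(\begin{smallmatrix}1&z\\0&I\end{smallmatrix}\right)u$. They are smooth functions of
$(z,u)$ with bounded derivatives, and the corresponding coordinates of $gu$ are $tt'$,
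$g^\flat h'$ and $z'$. By (i), the right derivatives of $\psi_{j+1}$ are therefore
$\ll t^{-j}X^{j-1}$. Under the last hypotheses of the lemma, the sum \eqref{B def} has
$O(C)$ non-zero terms, each with $t\gg1/C$. This gives the bound
$C^{j+1}X^{j-1}\le C^{2j}$.
\end{proof}

\begin{lemma}\label{bad}
If $h\in\mathcal H_j$ and $X$ is large, then $\mathcal X(h)$ contains
$O(H^j\rho^{-j-1})$ bad points.
\end{lemma}

\begin{proof}
Let $x$ be bad, and put $g=p(h,x)$. The reduced basis $D'\kappa'$ of $\Z^{j+1}g$ has
$D'_i>\rho_{j+1}$ for some $i$. The $i$-th column of $\kappa'^{-1}D'^{-1}$ is then a
non-zero vector of length $\ll1/\rho_{j+1}$ in the dual lattice $g^{-1}\Z^{j+1}$.

Let $h$ lie over $\tau D\kappa$, and write $x=\tau y$ with $y_i\in M_i^{-1}\Z$. The vectors
of the dual lattice are
\[
\begin{pmatrix}\kappa^{-1}D^{-1}(n-\nu y)\\ \nu\end{pmatrix},\qquad n\in\Z^j,\quad\nu\in\Z.
\]
So there is a non-zero pair $(n,\nu)$ with
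\[
|\nu|\ll1/\rho_{j+1},\qquad|n_i-\nu y_i|\ll D_i/\rho_{j+1}\quad(1\le i\le j).
\]
If $\nu=0$, then \eqref{H props} gives $|n_i|\ll\rho_j/\rho_{j+1}=1/\ell$. For large $X$
this forces $n=0$, a contradiction. Hence $1\le|\nu|\ll1/\rho$.

Given $\nu$, the point $y_i\in\R/\Z$ lies in one of $|\nu|$ arcs of length
$\ll D_i/(\rho|\nu|)$. The spacing of the grid is $D_i/H$, so these arcs contain
$\ll|\nu|+H/\rho\ll H/\rho$ of its points. Multiplying over the $j$ coordinates and
summing over $\nu$ proves the lemma.
\end{proof}

\end{document}
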